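\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Theorem}[Definition]{Theorem}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}

\begin{document}

\begin{center}
{\LARGE\bf Numerical semigroups with conductor close to the multiplicity are Weierstra\ss\ semigroups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{abstract}
Every numerical semigroup whose multiplicity $m$ and conductor $c$ satisfy $c-m\le m/(10\log_2m)$ is shown to be a Weierstra\ss\ semigroup. This bound is best possible up to a factor $O(\log m)$. It follows that almost all numerical semigroups of genus $g$ and given weight $w\le g^2/(4\log_2g)^4$ are Weierstra\ss\ semigroups, whereas the theorem of Eisenbud, Harris and Komeda requires $w<g$. By means of nodal curves we also realize every semigroup whose Ap\'ery elements are nearly equal.
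\end{abstract}

\section*{Introduction}

We work over an algebraically closed field $K$ of characteristic $0$, and $\log$ is the logarithm to the base $2$. A numerical semigroup $H$ with the gaps $\gamma_1<\dots<\gamma_g$ has genus $g$, conductor $c:=\gamma_g+1$ and weight $w:=\sum(\gamma_i-i)$. Its smallest positive element $m$ is its multiplicity, and $H$ is called primitive if $c\le 2m$. It is a Weierstra\ss\ semigroup if there is a point $P$ on a smooth projective curve such that $H$ consists of the pole orders at $P$ of the functions which are regular elsewhere. Hurwitz [Hu] asked which $H$ have this property.

Buchweitz [Bu] gave the first semigroup which does not have it. Eisenbud and Schreyer [ES] recently showed that $13$ is the smallest genus and $6$ the smallest multiplicity of such a semigroup. Knebl, Kunz and Waldi [KKW] translated the question into the existence of certain nodal plane curves, and in this way they realized all semigroups that arise from $\langle p,q\rangle$ by closing its greatest gaps. These include the hyperordinary semigroups of Rim and Vitulli [RV].

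The main existence theorem which does not assume a special pattern of the gaps is due to Eisenbud and Harris [EH], with a supplement by Komeda [Ko]: a primitive semigroup with $w\le g-1$ is a Weierstra\ss\ semigroup. Pflueger [Pf] extended it to arbitrary semigroups by means of an effective weight, which equals $w$ in the primitive case. The proofs produce a family of pointed curves of codimension $w$ in a moduli space of dimension $3g-2$, so they are confined to weights $O(g)$. They cover all primitive semigroups with given $m$ and $c$ only when $c-m$ is at most about $2\sqrt m$. On the other hand a typical semigroup of genus $g$ has weight of order $g^2$ (Kaplan and Ye [KY]).

Our main result (Theorem \ref{main}) is that {\it every numerical semigroup with
$$
c-m\ \le\ \frac{m}{10\log m}
$$
is a Weierstra\ss\ semigroup.} The gaps between $m$ and $c$ are arbitrary, and the weight can be of order $g^2/(\log g)^2$. The statement becomes false if the right hand side is replaced by $m/2+O(\sqrt m)$ (Example \ref{sharp}). Thus the range of $c-m$ in which Hurwitz's question always has a positive answer is determined up to a logarithmic factor. As consequences, there are at least $2^{g/(11\log g)-2}$ Weierstra\ss\ semigroups of genus $g$ (Corollary \ref{count}), and for each $w\le g^2/(4\log g)^4$ almost all semigroups of genus $g$ and weight $w$ are Weierstra\ss\ semigroups (Corollary \ref{weight}).

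In Section 1 we construct a single pointed curve of genus $O(n\log n)$ on which each of the $2^n$ subsets of $\{0,\dots,n-1\}$ is the set of gaps of a divisor (Theorem \ref{universal}). The branches of this curve over one point of $\PP^1$ imitate the $2$-adic distances of the integers $0,\dots,n-1$. The local computation is modelled on the theory of integer-valued polynomials and on Bhargava's $P$-orderings [Bh].

In Section 2 a double covering turns the gaps of a divisor into Weierstra\ss\ gaps. Double coverings are a familiar source of Weierstra\ss\ semigroups at their ramification points (see e.g.\ [KO]); the point used here is unramified.

Section 3 deals with semigroups which are far from primitive. We show that $H$ is a Weierstra\ss\ semigroup if for some $p\in H$, $p\ge4$, the non-zero elements of the Ap\'ery set with respect to $p$ differ by a factor of at most $1+1/(300\log p)$ (Theorem \ref{deep} and Corollary \ref{apery}). As in [KKW], the gaps are read off from the polynomials adjoint to a nodal curve.

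\section{A curve with divisors of arbitrary gap sequence}

Let $O:=K[[t]]$ and let $v$ be the valuation of $K((t))$. For $l\in\NN$ with binary expansion $l=\sum\varepsilon_i2^i$ put
$$
s(l):=\sum\varepsilon_i,\qquad \zeta_l:=\sum\varepsilon_it^{i-1}\in K[t,t^{-1}].
$$
For $l\ne j$ we have $v(\zeta_l-\zeta_j)=v_2(l-j)-1$, where $v_2$ is the $2$-adic valuation. Consider the Newton polynomials and the lattices spanned by them,
$$
N_j:=\prod_{i=0}^{j-1}(Y-\zeta_i),\qquad \Lambda_n:=\bigoplus_{j=0}^{n-1}O\,N_j .
$$
Legendre's formula $v_2(r!)=r-s(r)$ gives
\begin{align}
v(N_j(\zeta_l))&=s(l-j)-s(l)&&(l\ge j),\label{e1}\\
v(N_j'(\zeta_l))&=-s(l)-s(j-1-l)&&(l<j).\label{e2}
\end{align}

Starting with $N_j$, subtract for $i=j-1,\dots,0$ in turn a multiple of $N_i$ by an element of $tK[t]$, chosen so as to remove all positive powers of $t$ from the coefficient of $Y^i$. The result is a monic polynomial $b_j$ of degree $j$ with
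$$
b_j\in K[t^{-1}][Y],\qquad b_j-N_j\in t\Lambda_j .
$$
In particular $b_0,\dots,b_{n-1}$ is another basis of $\Lambda_n$.

Let $n,k,M$ be integers with $2\le n\le 2^k$ and $M\ge k$. For a system $\eta=(\eta_0,\dots,\eta_{n-1})$ with $\eta_l\in\zeta_l+t^MO$ and for $G\in K((t))[Y]$ of degree $<n$ set
$$
\Phi_\eta(G):=\bigl(t^{s(l)}G(\eta_l)\bigr)_{l=0,\dots,n-1}\in K((t))^n .
$$

\begin{Lemma}\label{local}
\begin{enumerate}
\item[(i)] For $G\in\Lambda_n$ we have $\Phi_\eta(G)\equiv\Phi_\zeta(G)\bmod t^{M-k+1}$.
\item[(ii)] $G\in\Lambda_n$ if and only if $\Phi_\eta(G)\in O^n$. Modulo $t$ the vector $\Phi_\eta(b_j)$ is a non-zero multiple of the $j$-th unit vector $(0\le j<n)$.
\item[(iii)] Every $F\in N_n+t^M\Lambda_{n+1}$ has $n$ roots $\eta_l\in\zeta_l+t^MO$ $(0\le l<n)$, and $v(F'(\eta_l))=-s(l)-s(n-1-l)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For distinct $i,l<n$ we have $v(\zeta_l-\zeta_i)\le k-2$, hence
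$$
(\eta_l-\zeta_i)/(\zeta_l-\zeta_i)\equiv1\bmod t^{M-k+2}.
$$

(i) We may assume $G=N_j$ with $j<n$. For the coordinates $l\ge j$ the assertion follows from this congruence, since $t^{s(l)}N_j(\zeta_l)\in O$ by \eqref{e1}. For $l<j$ we have $N_j(\zeta_l)=0$, and \eqref{e2} gives $v(t^{s(l)}N_j(\eta_l))\ge M-s(j-1-l)$. This is at least $M-k+1$, because $j-1-l<2^k-1$.

(ii) The $l$-th coordinate of $\Phi_\zeta(N_j)$ is zero for $l<j$ and has value $s(l-j)$ for $l\ge j$. So it is a unit for $l=j$ and lies in $tO$ otherwise. By (i) the same is true of $\Phi_\eta(N_j)$, and therefore of $\Phi_\eta(b_j)$. Thus $\Phi_\eta$ maps a basis of $\Lambda_n$ to a basis of $O^n$.

(iii) After division by a unit of $O$ we have $F=N_n+G$ with $G\in t^M\Lambda_n$. Then $F/N_n=1+\sum_ic_i/(Y-\zeta_i)$, where $c_i=G(\zeta_i)/N_n'(\zeta_i)$ lies in $t^MO$ by \eqref{e1} and \eqref{e2}. For $u\in O$ the element $\zeta_l+t^Mu$ is a root of $F$ if and only if
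$$
u+c_lt^{-M}+u\sum_{i\ne l}\frac{c_i}{\zeta_l-\zeta_i+t^Mu}=0 .
$$
Each term of the sum has the form $a/(1+a'u)$ with $a,a'\in tO$. Hence Hensel's lemma provides a solution $u\in O$. Finally $v(\eta_l-\eta_i)=v(\zeta_l-\zeta_i)$, so that $v(F'(\eta_l))$ is given by \eqref{e2}.
\end{proof}

Now fix $e\ge1$ and let $t:=x^e-1\in K[x]$, with the roots $\alpha_1,\dots,\alpha_e$. Since $t$ is a local parameter at $\alpha_i$, the completed local ring of the $x$-line at each $\alpha_i$ is identified with $O$. Put $R:=K[x,t^{-1}]$ and $U:=\operatorname{Spec}R$.

\begin{Definition}
Let $\nu\ge eM$. A polynomial $F=\sum_{j=0}^nf_jb_j\in R[Y]$ with $f_j\in K[x]$ is {\it admissible of type} $(n,\nu)$ if
\begin{enumerate}
\item[(a)] $F\in N_n+t^M\Lambda_{n+1}$ at each of the points $\alpha_i$,
\item[(b)] $\deg f_0=\nu+1$, $\deg f_n=\nu$, and $\deg f_j\le\nu$ for $0<j<n$.
\end{enumerate}
We write $X_F\subset U\times\PP^1$ for the curve defined by the homogenization of $F$ with respect to $Y$.
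\end{Definition}

Condition (a) only prescribes the $f_j$ modulo $t^M$, so admissible polynomials exist. The coefficients of the $b_j$ are regular at $x=\infty$. Hence by (b) $x^{-\nu-1}Y^{-n}F$ is an Eisenstein polynomial in $1/Y$ at $x=\infty$. Thus $F$ is irreducible over $K(x)$, and the function field $K(x,y)$ defined by $F$ has a single place $P$ over $x=\infty$. At this place $x$ has a pole of order $n$ and $y$ has a simple pole.

By the {\it pole order} of a function $f\ne0$ at $P$ we always mean the integer $-\ord_Pf$, whatever its sign. The {\it leading exponent} of $G=\sum g_jY^j\in K(x)[Y]\setminus\{0\}$ is the lexicographically greatest of the pairs $(\deg g_j,j)$. If $\deg_YG<n$ and $G$ has the leading exponent $(a,j)$, then
\begin{equation}\label{e3}
-\ord_PG(x,y)=na+j .
\end{equation}
The leading exponent of $F_Y$ is $(\nu,n-1)$, and $\ord_P(dx)=-n-1$. Therefore
\begin{equation}\label{e4}
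\ord_P(dx/F_Y)=n\nu-2 .
\end{equation}
By Lemma \ref{local}(iii) there are $n$ unramified places $Q_{il}$ $(0\le l<n)$ over $\alpha_i$, and at $Q_{il}$ the function $y$ has an expansion $\eta_{il}\in\zeta_l+t^MO$. Moreover $\mathcal O(-1)$ has no cohomology on $U\times\PP^1$, whence
\begin{equation}\label{e5}
H^0(X_F,\mathcal O(n-1))=\{G\in R[Y]\mid\deg_YG<n\}.
\end{equation}

For the rest of this section let $\nu=eM$. The admissible polynomials form a dense open subset of an affine space which is stable under adding $K$-multiples of $t^Mb_0,\dots,t^Mb_n$. As forms of degree $n$ these have no common zero on $U\times\PP^1$. By Bertini's theorem we can fix an admissible $F$ such that $X_F$ is smooth. Then $X_F$ contains no fiber of $U\times\PP^1\to U$, since a fiber would meet the horizontal component. Hence $X_F$ is the part over $U$ of the smooth projective curve $B$ with function field $K(x,y)$.

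Let $W$ be the divisor of poles of $y$ on $X_F$. Its degree is $\deg f_n=eM$, as $f_n$ does not vanish at the $\alpha_i$. The differential $dx/F_Y$ has the divisor $(n-2)W$ on $X_F$, the order $s(l)+s(n-1-l)$ at $Q_{il}$, and the order $neM-2$ at $P$. Hence $B$ has genus
\begin{equation}\label{e6}
h=(n-1)eM+e\sum_{l<n}s(l)\ \le\ en\,(M+k/2).
\end{equation}
For the inequality, note that each binary digit is $1$ for at most half of the numbers $0,\dots,n-1$.

For a divisor $\Delta$ on $B$ not involving $P$ let $L(\Delta+\infty P)$ be the union of the Riemann--Roch spaces $L(\Delta+aP)$. By \eqref{e5} we have, for arbitrary integers $u_{il}$,
\begin{multline}\label{e7}
L\Bigl((n-1)W+\sum_{i,l} u_{il}Q_{il}+\infty P\Bigr)\\
=\{G(x,y)\mid G\in R[Y],\ \deg_YG<n,\ v(G(\eta_{il}))\ge-u_{il}\text{ for all }i,l\}.
\end{multline}
Here the coefficients of $G$ are expanded at $\alpha_i$ when $\eta_{il}$ is substituted.

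\begin{Proposition}\label{orders}
For $d=(d_0,\dots,d_{n-1})\in\{0,\dots,e\}^n$ let
$$
\Delta(d):=(n-1)W+\sum_{i,l}s(l)Q_{il}-\sum_l\sum_{i\le d_l}Q_{il}.
$$
The pole orders at $P$ of the functions in $L(\Delta(d)+\infty P)$ are exactly the numbers $na+j$ with $0\le j<n$ and $a\ge d_j$.
\end{Proposition}

\begin{proof}
Write $G=\sum_{j<n}g_jb_j$ with $g_j\in R$. By Lemma \ref{local}(ii) the inequalities $v(G(\eta_{il}))\ge-s(l)$ hold for all $i,l$ if and only if all $g_j$ lie in $K[x]$. In this case the inequality with index $(i,l)$ is strict if and only if $g_l(\alpha_i)=0$. So by \eqref{e7} the $K[x]$-module $L(\Delta(d)+\infty P)$ has the basis
$$
(x-\alpha_1)\cdots(x-\alpha_{d_j})\,b_j\qquad(0\le j<n).
$$
The $j$-th basis element has the leading exponent $(d_j,j)$, and \eqref{e3} applies.
\end{proof}

Taking $e=1$ and $M=k=\lceil\log n\rceil$ we arrive at

\begin{Theorem}\label{universal}
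For every $n\ge2$ there are a smooth projective curve $B$ of genus at most $\frac32n\lceil\log n\rceil$ and a point $P\in B$ with the following property. For each $J\subset\{0,\dots,n-1\}$ there is a divisor $\Delta$, not involving $P$, such that $\NN\setminus J$ is the set of pole orders at $P$ of the functions in $L(\Delta+\infty P)$.
\end{Theorem}

\section{How far may the conductor exceed the multiplicity?}

\begin{Theorem}\label{main}
Let $H$ be a numerical semigroup with multiplicity $m\ge2$ and conductor $c$. If $c-m\le m/(10\log m)$, then $H$ is a Weierstra\ss\ semigroup.
\end{Theorem}

This will follow from Theorem \ref{universal} and the next proposition, which holds for any pointed curve.

\begin{Proposition}\label{double}
Let $P$ be a point of a smooth projective curve $B$ of genus $h$, let $n\ge1$ and $J\subset\{0,\dots,n-1\}$. Assume that $\Delta$ is a divisor, not involving $P$, such that $\NN\setminus J$ is the set of pole orders at $P$ of the functions in $L(\Delta+\infty P)$. Then for every $m\ge6h+n$ there is a double covering $C\to B$ with a point $P'$ over $P$ whose set of Weierstra\ss\ gaps is $\{1,\dots,m-1\}\cup(m+J)$.
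\end{Proposition}

\begin{proof}
a) For large $a$ the space $L(\Delta+aP)$ has dimension $a+1-|J|$, so $\deg\Delta=h-|J|$ by Riemann--Roch. Since $\deg(mP-\Delta)\ge2h$, there is $T\in L(mP-\Delta)$ with pole order $m$ at $P$. Let $D$ be a sum of $h$ general points. Then $L(D)=K$, and $D$ is disjoint from $P$, $\Delta$ and $\dv T$. Put
$$
A:=(m-n)P-2\Delta,\qquad E:=mP-\Delta-D .
$$
The divisor $A-2D$ has degree $\ge2h$, so it is non-special and free of base points. In particular there is $S_0\in L(A)$ such that $T^2-S_0$ vanishes on $2D$. For every $S\in S_0+L(A-2D)$ the function $\theta:=T^2-S$ belongs to $L(2E)$ and has pole order $2m$ at $P$. Outside of $P$ the divisors $2E$ and $A-2D$ agree. Hence the linear system in $|2E|$ spanned by these functions has no base points. By Bertini's theorem we can choose $S$ such that $\Gamma:=\dv\theta+2E$ is reduced. Its degree is $2(m-2h+|J|)>0$.

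The equation $z^2=\theta$ therefore defines an irreducible smooth double covering $C\to B$ with branch divisor $\Gamma$. Its genus is
$$
2h-1+(m-2h+|J|)=m-1+|J| .
$$
Over $P$ there are two points $P'$ and $P''$, at which $z/T$ takes the values $1$ and $-1$. At $P''$ the function $T-z$ has pole order $m$, and $(T+z)(T-z)=S$ has pole order $\le m-n$. Hence
\begin{equation}\label{e8}
\ord_{P''}(T+z)\ge n .
\end{equation}

b) Let $f$ be a function on $C$ whose only pole is $P'$, of order $\mu$ with $0<\mu<m+n$. Write $f=\psi+\varphi z$ with $\psi,\varphi\in K(B)$. The conjugate $\psi-\varphi z$ has its only pole at $P''$. Therefore $\varphi z$ has pole order $\mu$ at $P'$, and $\varphi$ has pole order $\mu-m<n$ at $P$. Further $\psi$ and $\varphi^2\theta$ are regular on $B\setminus\{P\}$. As $\Gamma$ is reduced, this implies $\varphi\in L(\Delta+D+\infty P)$.

Consider the function
$$
\psi-\varphi T=f-\varphi\,(T+z)\in K(B).
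$$
By \eqref{e8} the right hand side is regular at $P''$, so the function is regular at $P$. The left hand side shows that its other poles are bounded by $D$. Thus it lies in $L(D)=K$. It follows that $\varphi T$ is regular at the points of $D$. Since $T$ is a unit there, $\varphi\in L(\Delta+\infty P)$, and so $\mu-m\in\NN\setminus J$.

We have shown that the $m-1+|J|$ numbers in $\{1,\dots,m-1\}\cup(m+J)$ are gaps at $P'$. As their number is the genus of $C$, there are no other gaps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $c=m$, then $H$ is the semigroup of a general point on a curve of genus $m-1$. Otherwise $n:=c-m\ge2$, and the set of gaps of $H$ is $\{1,\dots,m-1\}\cup(m+J)$ with $J\subset\{1,\dots,n-1\}$. Since $2n\le m$ we have $\lceil\log n\rceil\le\log m$. The genus $h$ of the curve in Theorem \ref{universal} therefore satisfies
$$
6h+n\le9n\log m+n\le10n\log m\le m,
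$$
and Proposition \ref{double} applies.
\end{proof}

Let $g\ge2$ and $n:=\lfloor g/(11\log g)\rfloor$. For $J\subset\{1,\dots,n-1\}$ put $m:=g+1-|J|$, and let $H_J$ be the complement of $\{1,\dots,m-1\}\cup(m+J)$ in $\NN$. If $J\ne\emptyset$, then
$$
m\ge g-n\ge10n\log g\ge10n\log m .
$$
So each $H_J$ is a primitive semigroup of genus $g$ to which Theorem \ref{main} applies. Different $J$ give different semigroups, and we obtain

\begin{Corollary}\label{count}
For $g\ge2$ there are at least $2^{g/(11\log g)-2}$ Weierstra\ss\ semigroups of genus $g$.
\end{Corollary}

\begin{Corollary}\label{weight}
Let $\epsilon>0$ and let $g$ be sufficiently large in terms of $\epsilon$. Then for every $w\le g^2/(4\log g)^4$ the proportion of Weierstra\ss\ semigroups among all numerical semigroups of genus $g$ and weight $w$ is at least $1-\epsilon$.
\end{Corollary}

\begin{proof}
A semigroup of genus $g$ and weight $w$ is determined by the partition of $w$ formed by the non-zero numbers $\gamma_i-i$. Conversely a partition $\lambda_1\ge\dots\ge\lambda_r$ with $\lambda_1+r\le n$ belongs to $H_J$ for $J=\{\lambda_i+r-i\mid1\le i\le r\}$. So it suffices to show that a proportion $\ge1-\epsilon$ of the partitions of $w$ satisfy $\lambda_1+r\le n$.

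For $w<n$ they all do. For $w\ge n$ the number $w$ is large, and we use the theorem of Erd\H os and Lehner [EL]: apart from a proportion tending to $0$ as $w\to\infty$, the partitions of $w$ have $(1+o(1))\frac{\sqrt6}{2\pi}\sqrt w\,\ln w$ parts. By conjugation the same estimate holds for $\lambda_1$. Hence for a proportion $\ge1-\epsilon$ of the partitions
$$
\lambda_1+r\le\sqrt w\,\ln w\le\frac{g}{16(\log g)^2}\cdot2\ln g\le\frac{g}{11\log g},
$$
and so $\lambda_1+r\le n$.
\end{proof}

Buchweitz's argument [Bu] shows how close Theorem \ref{main} is to the truth.

\begin{Example}\label{sharp}
For large $m$ let $n:=\lceil m/2+5\sqrt m\,\rceil<m$ and $r:=\lceil\sqrt n\,\rceil$. Let $J\subset\{1,\dots,n\}$ consist of the first $r$ numbers, the last $r$ numbers and the multiples of $r$. Then $|J|\le3r$ and $J+J=\{2,\dots,2n\}$. The semigroup with the gaps $\{1,\dots,m-1\}\cup(m+J)$ has $c-m=n+1$. Every integer from $2$ to $2m+2n$ is a sum of two of its gaps, and
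$$
2m+2n-1>3m+9r-6\ge3g-3 .
$$
If it were a Weierstra\ss\ semigroup, the products of two holomorphic differentials would have more than $3g-3$ different orders at one point. This is impossible, as the holomorphic quadratic differentials form a space of dimension $3g-3$.
\end{Example}

\section{Nodal curves and semigroups with nearly equal Ap\'ery elements}

Let $H$ be a numerical semigroup and $p\in H$, $p\ge3$. For $1\le i\le p-1$ let $\omega_i=\kappa_ip+i$ be the smallest element of $H$ congruent to $i$ modulo $p$. The $\omega_i$ are the non-zero elements of the Ap\'ery set, and the $\kappa_i$ are the Kunz coordinates of $H$ with respect to $p$. The gaps of $H$ are the numbers $rp+i$ with $0\le r<\kappa_i$, so $g=\sum\kappa_i$.

For a Weierstra\ss\ semigroup the $\kappa_i$ are, up to a shift, the scrollar invariants of a covering of $\PP^1$ of degree $p$. Existence theorems for scrollar invariants, such as those of [Co] and [VV], prescribe them as an unordered family. Here each $\kappa_i$ has to be attached to its own residue class at a point of total ramification.

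\begin{Theorem}\label{deep}
Let $p\ge3$, $k:=\lceil\log(p+1)\rceil$, $e\ge1$ and $\kappa\ge90ek$ be integers. Then any integers $\kappa_1,\dots,\kappa_{p-1}$ between $\kappa-e$ and $\kappa$ are the Kunz coordinates with respect to $p$ of a Weierstra\ss\ semigroup.
\end{Theorem}

We first note two consequences. In both $p\ge4$, so that $k\le\frac32\log p$.

\begin{Corollary}\label{apery}
If $p\ge4$ and $\max\omega_i\le\bigl(1+\frac1{300\log p}\bigr)\min\omega_i$, then $H$ is a Weierstra\ss\ semigroup.
\end{Corollary}

\begin{proof}
Put $\kappa:=\max\kappa_i$, $e:=\max(1,\kappa-\min\kappa_i)$ and $\sigma:=\max\omega_i-\min\omega_i$. We have $\sigma\ge p-2\ge p/2$ and $p(\kappa-\min\kappa_i)\le\sigma+p-2$, hence $pe\le2\sigma$. Therefore $90ek\le270\,\sigma(\log p)/p\le\min\omega_i/p<\kappa+1$.
\end{proof}

\begin{Corollary}
Let $p\ge4$ and $g\ge405\,p\log p$. Among the numerical semigroups of multiplicity $p$ and genus $g$ the proportion of Weierstra\ss\ semigroups is at least $(2000\log p)^{-(p-2)}$.
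\end{Corollary}

\begin{proof}
Write $g=q_1+\dots+q_{p-1}$ with integers $q_i$ differing by at most $1$, and let $r:=\lfloor g/(270k(p-1))\rfloor\ge1$. Choose $u_1,\dots,u_{p-2}\in\{0,\dots,r\}$ and put $u_0=u_{p-1}=0$. Theorem \ref{deep} applies to the positive integers $\kappa_i:=q_i+u_i-u_{i-1}$, with $e=2r+1$ and $\kappa=\min q_i+r+1$. This gives $(r+1)^{p-2}$ Weierstra\ss\ semigroups of multiplicity $p$ and genus $g$. The number of all semigroups with these invariants is at most $\binom{g-1}{p-2}\le(3g/(p-2))^{p-2}$, and $(r+1)(p-2)/(3g)\ge1/(1215k)$.
\end{proof}

For the proof of Theorem \ref{deep} we place the nodes of a second curve on the curve $B$ of Section 1, in a prescribed divisor class of $B$. Let $n:=p-1$ and $M:=2k$. Since $p+1\le2^k$, Lemma \ref{local} holds for $n$, and also for $p$ and $p+1$ in place of $n$. Let $B$, $P$, $W$, $Q_{il}$, $\eta_{il}$ be as in Section 1, for an admissible polynomial of type $(n,eM)$. By \eqref{e6} the genus of $B$ is $h\le\frac52enk$. Set $d_l:=\kappa-\kappa_{n-l}\in\{0,\dots,e\}$ for $0\le l<n$, and
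$$
Z_0:=\sum_{i,l}\bigl(s(n-l)+10k\bigr)Q_{il}+\sum_l\sum_{i\le d_l}Q_{il}.
$$
All $en$ coefficients of $Z_0$ lie between $10k+1$ and $12k$. Hence
\begin{equation}\label{e9}
4h+2\le\deg Z_0\le12enk .
\end{equation}
We regard the points of $B$ outside of $P$, $W$ and the $Q_{il}$ as points of $U\times\mathbb A^1$.

\begin{Proposition}\label{nodal}
Let $\nu\ge100ek$. A general divisor $Z\in|Z_0|$ consists of distinct points of $U\times\mathbb A^1$, and there is an admissible polynomial $F^*$ of type $(p,\nu)$ such that $X_{F^*}$ is irreducible, has nodes at the points of $Z$ and is smooth elsewhere.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{deep}]
Apply Proposition \ref{nodal} with $\nu:=\kappa+10ek$. Let $C$ be the smooth projective model of $X_{F^*}$ and $P^*$ its point over $x=\infty$. Let $\eta^*_{il}\in\zeta_l+t^MO$ $(0\le l\le n)$ be the roots of $F^*$ at $\alpha_i$. Denote by $\mathfrak a$ the set of all $G\in R[Y]$ with $\deg_YG<n$ which vanish on $Z$ and satisfy
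\begin{equation}\label{e10}
v(G(\eta^*_{il}))\ge-s(l)-s(n-l)\qquad(1\le i\le e,\ 0\le l<n).
\end{equation}

a) {\it The holomorphic differentials on $C$ are those $G\,dx/F^*_Y$ with $G\in\mathfrak a$ which are regular at $P^*$.}

Every differential has the form $G\,dx/F^*_Y$ with a unique $G\in K(x)[Y]$ of degree $<p$. By Euler's formula the sum of $G/F^*_Y$ over the roots of $F^*$ is the coefficient of $Y^{p-1}$ in $G$ divided by the leading coefficient of $F^*$. The trace of a holomorphic differential is holomorphic on $\PP^1$, hence zero. So we need only consider $G$ of degree $\le p-2$.

A differential is regular on the normalization of $X_{F^*}$ if and only if it is a section of the dualizing sheaf $\mathcal O(p-2)\,dx/F^*_Y$ which vanishes at the nodes. By \eqref{e5}, applied to $F^*$, this means that $G$ lies in $R[Y]$ and vanishes on $Z$. Regularity over $\alpha_i$ means that $G(\eta^*_{il})/F^*_Y(\eta^*_{il})\in O$ for $0\le l\le n$. These $p$ quotients have the sum zero, so the condition for $l=n$ follows from the others. By Lemma \ref{local}(iii) the others are the inequalities \eqref{e10}.

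b) {\it The leading exponents of the non-zero elements of $\mathfrak a$ are the pairs $(a,j)$ with $0\le j<n$ and $a\ge d_j+10ek$.}

We claim that $\eta^*_{il}$ may be replaced by $\eta_{il}$ in \eqref{e10}. Fix $i$, and let $\eta$ and $\eta^*$ be the two systems $(\eta_{il})_{l<n}$ and $(\eta^*_{il})_{l<n}$. For either system the inequalities say that the $l$-th coordinate of $\Phi(G)$ has value $\ge-s(n-l)$, where $0\le s(n-l)\le k$. If they hold for one system, then $G\in t^{-k}\Lambda_n$ by Lemma \ref{local}(ii). As $M=2k$, Lemma \ref{local}(i) gives $\Phi_\eta(G)\equiv\Phi_{\eta^*}(G)\bmod t$, so they hold for the other system as well.

Now \eqref{e7} shows that restriction to $B$ identifies $\mathfrak a$ with $L(\Delta'+\infty P)$, where
$$
\Delta':=(n-1)W+\sum_{i,l}\bigl(s(l)+s(n-l)\bigr)Q_{il}-Z=\Delta(d)-10k\sum_{i,l}Q_{il}-(Z-Z_0).
$$
We have $Z-Z_0=\dv\psi$ with a function $\psi$ which is a unit at $P$, and $\dv t=\sum Q_{il}-enP$. Hence
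$$
L(\Delta'+\infty P)=\psi\,t^{10k}\,L(\Delta(d)+\infty P).
$$
By Proposition \ref{orders} the pole orders at $P$ in this space are the $na+j$ with $0\le j<n$ and $a\ge d_j+10ek$. In view of \eqref{e3} this proves b).

c) Let $G\in\mathfrak a$ have the leading exponent $(a,j)$. Formulas \eqref{e3} and \eqref{e4}, now applied to $F^*$, give
$$
\ord_{P^*}(G\,dx/F^*_Y)+1=p\nu-1-pa-j=p(\nu-a-1)+(n-j).
$$
By b), for fixed $j$ the number $\nu-a-1$ runs through all integers less than $\kappa-d_j=\kappa_{n-j}$. The gaps at $P^*$ are the orders of the holomorphic differentials increased by $1$. So by a) they are the numbers $rp+i$ with $1\le i\le p-1$ and $0\le r<\kappa_i$.
\end{proof}

It remains to prove Proposition \ref{nodal}. For $q\le p$ let $\mathcal E_q:=\bigoplus_{j=0}^q\mathcal O_{\PP^1}b_j$, a trivial vector bundle on the $x$-line whose local sections lie in $K(x)[Y]$. Its completion at $\alpha_i$ is $\Lambda_{q+1}$. At every other point, including $\infty$, its stalk consists of the polynomials of degree $\le q$ with regular coefficients. For a finite set $Z\subset U\times\mathbb A^1$ let $\mathcal E_{q,Z}\subset\mathcal E_q$ be the subsheaf of the $G$ such that $G$, $G_x$ and $G_Y$ vanish on $Z$. It is again a vector bundle of rank $q+1$.

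For a vector bundle $\mathcal F$ on $\PP^1$ let $\mu(\mathcal F)$ be the smallest degree in its decomposition into line bundles, and let $\mathcal F(r)$ be its twist by $r\cdot\infty$. We have $\mu(\mathcal F)\ge-r$ if and only if $H^1(\mathcal F(r-1))=0$.

\begin{Lemma}\label{half}
Let $q\in\{\lfloor p/2\rfloor,\lceil p/2\rceil\}$, and let $Z'$ be a set of at most $6enk$ general points of $B$. Then $\mu(\mathcal E_{q,Z'})\ge-48ek$.
\end{Lemma}

\begin{proof}
Put $\rho:=24ek$. It suffices to show that the evaluation of $G$, $G_x$, $G_Y$ on $Z'$ maps
$$
H^0(\mathcal E_q(2\rho-1))=\Bigl\{\sum_{j\le q}g_jb_j\Bigm| g_j\in K[x],\ \deg g_j<2\rho\Bigr\}
$$
onto $K^{3|Z'|}$, for then $H^1(\mathcal E_{q,Z'}(2\rho-1))=0$. Surjectivity is an open condition on $Z'$. Since $n/4\le\lfloor(q+1)/2\rfloor\le n$, we may take for $Z'$ a set lying in $\rho$ general fibers $x=\xi$ of $B$, with at most $\lfloor(q+1)/2\rfloor$ points in each. By Hermite interpolation in $x$ we can prescribe $G(\xi,Y)$ and $G_x(\xi,Y)$ as arbitrary polynomials of degree $\le q$, for all these $\xi$ at once. Hermite interpolation in $Y$ then yields any values of $G$, $G_x$, $G_Y$ on $Z'$.
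\end{proof}

\begin{Lemma}\label{whole}
A general $Z\in|Z_0|$ is reduced and consists of points of $U\times\mathbb A^1$ with distinct $x$-coordinates. It satisfies $\mu(\mathcal E_{p,Z})\ge-97ek$.
\end{Lemma}

\begin{proof}
By \eqref{e9} the divisor $Z_0$ is very ample, so a general $Z$ is reduced and avoids any given finite set. The pairs of distinct points of $B$ with the same $x$-coordinate form a family of dimension $1$, and each pair imposes two conditions on $|Z_0|$. Hence a general $Z$ contains no such pair.

By \eqref{e9} we can write $\deg Z_0=\delta_1+\delta_2$ with $2h<\delta_1,\delta_2\le6enk$. The symmetric powers $B^{(\delta_1)}$ and $B^{(\delta_2)}$ are projective bundles over the Jacobian of $B$. Therefore the variety of pairs $(Z_1,Z_2)\in B^{(\delta_1)}\times B^{(\delta_2)}$ with $Z_1+Z_2\in|Z_0|$ is irreducible, and it maps onto each of $B^{(\delta_1)}$, $B^{(\delta_2)}$ and $|Z_0|$. With $q_1:=\lfloor p/2\rfloor$ and $q_2:=\lceil p/2\rceil$, Lemma \ref{half} now shows that a general $Z$ is a sum $Z_1+Z_2$ such that $\mathcal E_{q_1,Z_1}$ and $\mathcal E_{q_2,Z_2}$ both have $\mu\ge-48ek$.

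The rule $G_1\otimes G_2\mapsto t^kG_1G_2$ defines a homomorphism
$$
\mathcal E_{q_1,Z_1}\otimes\mathcal E_{q_2,Z_2}\longrightarrow\mathcal E_{p,Z}(ek).
$$
This is clear except at the $\alpha_i$. There we have $v(t^kG_1(\zeta_l)G_2(\zeta_l))\ge k-2s(l)\ge-s(l)$ for $0\le l\le p$, so that $t^kG_1G_2\in\Lambda_{p+1}$ by Lemma \ref{local}(ii). The homomorphism is surjective at the generic point. Hence every line bundle summand of the target receives a non-zero map from a line bundle of degree $\ge-96ek$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nodal}]
Let $Z$ be as in Lemma \ref{whole}. The global sections of $\mathcal E_{p,Z}(\nu+1)$ are the polynomials $\sum_{j\le p}f_jb_j$ with $f_j\in K[x]$, $\deg f_j\le\nu+1$, which are singular at all points of $Z$. The subsheaf
$$
\mathcal F:=t^M\,\mathcal E_{p,Z}(\nu-1-eM)\subset\mathcal E_{p,Z}(\nu+1)
$$
has $\mu(\mathcal F)\ge\nu-1-99ek\ge0$. So $H^1(\mathcal F)=0$, and $\mathcal F$ is generated by its global sections. Near $\infty$ and the $\alpha_i$ the sheaves $\mathcal E_{p,Z}$ and $\mathcal E_p$ agree. The vanishing of $H^1(\mathcal F)$ therefore allows us to prescribe the $f_j$ modulo $t^M$, together with their coefficients of $x^\nu$ and $x^{\nu+1}$. Thus there is an admissible polynomial $F_0$ of type $(p,\nu)$ which is singular on $Z$. All elements of $F_0+H^0(\mathcal F)$ have the same properties. Let $F^*$ be a general one.

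Over $U$ the space $H^0(\mathcal F)$ generates $\mathcal E_{p,Z}$. Its restriction to a fiber $x=\xi$ which does not meet $Z$ consists of all polynomials of degree $\le p$. If the fiber contains the point $(\xi,\eta)\in Z$, then the restriction consists of all multiples of $(Y-\eta)^2$ of degree $\le p$. Hence there are no base points in $(U\times\PP^1)\setminus Z$, and $X_{F^*}$ is smooth outside of $Z$ by Bertini's theorem. All these restrictions have dimension $\ge p-1\ge2$, so the general $F^*$ vanishes on no fiber. Being irreducible over $K(x)$, it defines an irreducible curve.

Finally, for $(\xi,\eta)\in Z$ the stalk of $\mathcal E_{p,Z}$ at $\xi$ contains $(x-\xi)^2$, $(x-\xi)(Y-\eta)$ and $(Y-\eta)^2$. So every quadratic form occurs as the term of order $2$ at $(\xi,\eta)$ of an element of $H^0(\mathcal F)$. For $F^*$ this term is non-degenerate, that is, $(\xi,\eta)$ is a node.
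\end{proof}

One question is left open by Theorem \ref{main} and Example \ref{sharp}: Is there an $\epsilon>0$ such that every numerical semigroup with $c\le(1+\epsilon)m$ is a Weierstra\ss\ semigroup? By Proposition \ref{double} it would suffice to prove Theorem \ref{universal} with curves of genus $O(n)$, which may depend on $J$. The number of Weierstra\ss\ semigroups of genus $g$ would then grow exponentially.

\end{document}
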